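# Approximating Convex Sets by Polytopes in Gaussian Space: Tight Bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many halfspaces are needed to approximate an arbitrary convex subset of $\mathbb R^n$ to error $\varepsilon$ under the gaussian measure? For constant error, the known bounds were $2^{\Omega(\sqrt n)}$ and $2^{O(n)}$. We show that the answer is $(1/\varepsilon)^{\Theta(n)}$, for all large $n$ and all $\varepsilon$ bounded away from $1/2$.

The lower bound has two regimes. In the first, we construct a convex set on which every intersection of $2^{cn}$ halfspaces has error close to the trivial value $1/2$. In the second, we construct a convex set for which error $\varepsilon$ requires $(1/\varepsilon)^{\Omega(n)}$ halfspaces. Both proofs use gaussian width to bound the Hessian of a piecewise linear convex function.

## 1 Introduction

*Polyhedral approximation* asks how few linear inequalities describe a convex set up to a small error. The classical theory measures the error by Hausdorff distance or by volume. In learning and testing, the natural measure is instead the probability of misclassifying a random point. De, Nadimpalli and Servedio [DNS24] began the systematic study of this question for the standard gaussian measure $\gamma$.

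An *$N$-polytope* is an intersection of at most $N$ closed halfspaces. It may be unbounded, and we count $\emptyset$ and $\mathbb R^n$ as halfspaces. Let $N(n,\varepsilon)$ be the least $N$ such that every convex $K\subseteq\mathbb R^n$ has an $N$-polytope $P$ with
$$\gamma(K\triangle P)\le\varepsilon .$$

The polytope need not contain $K$ or lie inside it, and this freedom is powerful. For example, $2^{\Theta(\sqrt n)}$ halfspaces are necessary and sufficient to approximate the ball of measure $1/2$ to small constant error [DNS24]. It was not known whether every convex set admits an approximation of subexponential size. We consider two regimes.

- **(a) Constant error.** We show that exponentially many halfspaces are needed, even for error $0.49$.
- **(b) Small error.** We determine the joint dependence on $n$ and $\varepsilon$, up to a constant factor in the exponent.

### 1.1 Our Results

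Throughout, $c$ and $C$ denote positive absolute constants unless a dependence is indicated. Their values may change between occurrences.

**Theorem 1.1 (Upper Bound).** *For all $n\ge1$ and $0<\varepsilon\le 1/2$, we have $N(n,\varepsilon)\le (C/\varepsilon)^{4n}$.*

**Theorem 1.2 (Constant Error).** *For every $\eta\in(0,1/2)$ there is $c_\eta>0$ such that the following holds for all sufficiently large $n$. There is a convex $K\subseteq\mathbb R^n$ such that every $N$-polytope $P$ with $N\le e^{c_\eta n}$ satisfies*
$$\gamma(K\triangle P)>\tfrac12-\eta .$$

**Theorem 1.3 (Small Error).** *There are absolute constants $c,\varepsilon_0,n_0>0$ such that $N(n,\varepsilon)\ge(1/\varepsilon)^{cn}$ for all $n\ge n_0$ and $0<\varepsilon\le\varepsilon_0$.*

Since $N(n,\varepsilon)$ is nonincreasing in $\varepsilon$, the three theorems combine as follows.

**Corollary 1.4.** *Fix $\eta>0$. For all sufficiently large $n$, uniformly in $0<\varepsilon\le 1/2-\eta$,*
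$$\log N(n,\varepsilon)=\Theta\big(n\log(1/\varepsilon)\big).$$

**Remark 1.5 (Range of the error).** One of $\emptyset$ and $\mathbb R^n$ always has error at most $1/2$. Hence the constant $1/2$ in Theorem 1.2 is optimal.

**Remark 1.6 (Learning).** For constant error, convex sets can be learned under $\gamma$ in time $n^{O(\sqrt n)}$ using polynomial threshold functions as hypotheses [KOS08]. By Theorem 1.2, a learner that outputs an explicit intersection of halfspaces needs time $2^{\Omega(n)}$ just to write its answer.

### 1.2 Related Work

**Gaussian approximation by polytopes.** The closest earlier work is [DNS24], which proves $N(n,\varepsilon)\le(n/\varepsilon)^{O(n)}$ and, for small constant error, $N(n,\varepsilon)\ge 2^{\Omega(\sqrt n)}$. The latter is the best previous lower bound for constant error that we know of.

Two natural methods cannot go much further. Counting arguments are limited because, at constant accuracy, convex sets are described by $n^{O(\sqrt n)}$ Hermite coefficients [KOS08]. Arguments based on convex influence, the rate at which the measure grows under dilation, are limited because that rate is always $O(\sqrt n)$.

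**Sparsification of gaussian processes.** Nadimpalli [Nad26], improving on De, Nadimpalli, O'Donnell and Servedio [DNOS26], proved an optimal dimension-free sparsification theorem for suprema of gaussian processes. Gorodzha, Hoehner and Kur [GHK26, Appendix A.6] deduced that $N(n,\varepsilon)\le e^{C_\varepsilon n}$. Theorem 1.1 follows the same route, with Nadimpalli's interpolation idea, and uses a volumetric covering bound to obtain the right dependence on $\varepsilon$. Our main contributions are the lower bounds.

**Testing sparsity.** Barman, Bhattacharyya and Ghoshal [BBG16] test whether vectors are sparse in an *unknown* dictionary without searching for the dictionary. They use gaussian width as a surrogate: sparsity forces the width to be small, and small width yields an approximate sparse representation. Width plays a similar role in our proof of Theorem 1.2. In our problem, the analogue of the unknown dictionary is the set of directions in which a piecewise linear function bends.

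### 1.3 Discussion

We want a test that every polytope with few facets passes and that some convex set fails.

Let $g$ be a maximum of $N$ affine functions. Its Hessian is a nonnegative combination of rank-one matrices $uu^\top$, and only $N^2$ unit vectors $u$ occur. The Hessian of a general convex function can use the whole sphere. Gaussian width separates these situations, since it is $O(\sqrt{\log N})$ for $N^2$ unit vectors and about $\sqrt n$ for the sphere.

To exploit the gap, we use a matrix $A(z)$ that depends linearly on a gaussian vector $z$. It has operator norm $O(1)$ and many singular values of constant size. However, for each fixed pair of unit vectors, the associated bilinear form is a gaussian variable with standard deviation $O(1/\sqrt n)$. Thus the Hessian of $g$ sees $A(z)$ only at scale $\sqrt{(\log N)/n}$. Two integrations by parts then show that $g$ is nearly uncorrelated with the cubic polynomial $x^\top A(z)y$. On the other hand, the operator norm bound lets us add a constant multiple of this cubic to the equation of a ball without losing convexity.

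Counting directions cannot give more than $2^{O(n)}$, which is the size of a net of the sphere. For small error we therefore replace $z$ by $\sin kz$. The function $g$ bends along convex sets, and an oscillation of frequency $k$ averages out on any convex set of measure at least $k^{-cn}$. This supplies the additional factor $\log k$ in the exponent.

### 1.4 Future Work

**Explicit sets.** Our hard sets depend on a randomly chosen tensor. It would be interesting to have an explicit example.

**The exponent.** Our upper and lower bounds on $\log N(n,\varepsilon)$ differ by a constant factor, which we have not tried to optimize.

**Extended formulations.** Does an exponential lower bound hold for linear images of polytopes with few facets?

## 2 Preliminaries

We write $|\cdot|$ for the Euclidean norm and $B$ for its unit ball. Unless stated otherwise, expectations and $L_p$ norms $\|\cdot\|_p$ refer to a standard gaussian vector $X$, whose density is $\varphi$. The *gaussian width* of a bounded set $T$ is
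$$\omega(T)=\mathbf E\sup_{a\in T}\langle a,X\rangle .$$
On a hyperplane, $\gamma^+$ denotes surface measure weighted by $\varphi$. Sines and cosines of vectors, and the product $\circ$, are taken coordinatewise.

Lower bounds pass to higher dimensions. Indeed, if an $N$-polytope approximates $K\times\mathbb R^j$ to error $\varepsilon$, then one of its slices approximates $K$ to error $\varepsilon$.

We use the following standard facts.

- **Poincaré inequality.** $\operatorname{Var}f\le\mathbf E|\nabla f|^2$. Also, an $L$-Lipschitz function is within $CL$ of its median in $L_4$.
- **Brascamp–Lieb inequality [BL76].** If $Q$ is convex and $\gamma(Q)>0$, then $\operatorname{Var}(\langle v,X\rangle\mid X\in Q)\le|v|^2$.
- **Urysohn's inequality.** For compact $T\subset\mathbb R^n$, $(\operatorname{vol}T/\operatorname{vol}B)^{1/n}\le\omega(T)/\omega(B)$. Moreover, $\omega(B)\ge\sqrt n/2$.
- **Log-concave densities.** Marginals of log-concave densities are log-concave [Pré73]. A log-concave density $p$ on $\mathbb R$ satisfies $-\int p\log p\le 1-\log\sup p$ [BM11].

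The next two lemmas are routine and are proved in the appendix.

**Lemma 2.1 (Gauge).** *Let $K\subseteq\mathbb R^n$ be closed and convex with $\gamma(K)\ge\beta>0$. There are a point $X_0$ and a compact set $T$ with $0\in T\subseteq\beta^{-1}B$ such that $g(X)=\max_{a\in T}\langle a,X-X_0\rangle$ satisfies $K=\{g\le1\}$, and*

1. *$\omega(T)\le3\beta^{-3/2}$;*
2. *$\gamma\{1-w<g\le1+w\}\le Cw\sqrt{n/\beta}$ for $0<w\le1/2$.*

*If $K$ is an $N$-polytope, then $T$ can be taken to have at most $N+1$ points.*

**Lemma 2.2 (A flat trilinear form).** *For every $m$ there are signs $J_{ijl}\in\{\pm1\}$ such that*
$$F(x,y,z)=\frac1m\sum_{i,j,l=1}^mJ_{ijl}\,x_iy_jz_l$$
*has the following properties.*

1. *$|F(x,y,z)|\le\frac{10}{\sqrt m}|x||y||z|$ for all $x,y,z\in\mathbb R^m$.*
2. *The Hessian of $F$ has operator norm at most $40$ on the ball of radius $2\sqrt m$ in $\mathbb R^{3m}$.*
3. *Suppose the $3m$ coordinates of $x,y,z$ are independent and centered, with variances $v_1,v_2,v_3$ in the three groups. Then $\mathbf E F^2=m\,v_1v_2v_3$.*

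We fix such an $F$ for each $m$.

### 2.1 The Hessian of a Piecewise Linear Function

Let $g=\max_i\ell_i$, where the $\ell_i$ are finitely many affine functions with slopes $a_i$. Discard repeated pieces, and discard pieces whose *cell* $Q_i=\{g=\ell_i\}$ has empty interior. A *ridge* is an intersection $R=Q_i\cap Q_j$ of dimension $n-1$. It is a convex subset of a hyperplane. Put
$$\kappa_R=|a_i-a_j|,\qquad u_R=(a_i-a_j)/\kappa_R .$$

Let $M$ be a smooth real or complex $n\times n$ matrix field whose derivatives of order at most two grow polynomially. Define
$$\mathcal DM=\varphi^{-1}\sum_{p,q}\partial_p\partial_q(M_{pq}\varphi)=\sum_{p,q}(X_p-\partial_p)(X_q-\partial_q)M_{pq}.$$

**Lemma 2.3 (Ridge formula).** *If all slopes of $g$ lie in $T$, then*
$$\mathbf E[g\,\mathcal DM]=\sum_R\kappa_R\int_Ru_R^\top Mu_R\,d\gamma^+
\qquad\text{and}\qquad
\sum_R\kappa_R\,\gamma^+(R)\le\omega(T).$$

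*Proof.* Since $g$ is Lipschitz, one integration by parts gives
$$\mathbf E[g\,\mathcal DM]=-\sum_i\int_{Q_i}\sum_{p,q}(a_i)_p\,\partial_q(M_{pq}\varphi).$$
Apply the divergence theorem on each cell. On $R=Q_i\cap Q_j$, the outer normals of $Q_i$ and $Q_j$ are $-u_R$ and $u_R$. The two boundary terms therefore add to $\int_R(a_i-a_j)^\top Mu_R\,d\gamma^+$, which proves the identity.

For $M=I$, the right side of the display equals $\mathbf E\langle\nabla g,X\rangle$, and this is at most $\omega(T)$. ∎

## 3 Analysis for the Upper Bound

We first show that rounding the slopes of a maximum costs little, provided that the intercepts are adjusted. The idea of interpolating and applying the Brascamp–Lieb inequality on cells is due to Nadimpalli [Nad26].

**Lemma 3.1.** *Let $g=\max_{i\le M}(\langle a_i,X\rangle+b_i)$, and suppose $|a_i'-a_i|\le\delta$ for all $i$. There are $b_i'\in[-\infty,\infty)$ such that*
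$$\big\|g-\max_i(\langle a_i',X\rangle+b_i')\big\|_2\le\delta .$$

*Proof.* Put $v_i=a_i'-a_i$. For $0\le s\le1$, let
$$e(s)=\inf_{b'}\big\|g-\max_i(\langle a_i+sv_i,X\rangle+b_i')\big\|_2,$$
where the $b_i'$ are not all $-\infty$. Then $e(0)=0$, and $e$ is $\delta\sqrt n$-Lipschitz. Along a minimizing sequence, $\max_ib_i'$ stays bounded. By compactness and dominated convergence, the infimum is attained.

Fix $s<1$ and a minimizer. Discard redundant pieces as in Section 2.1, and let $Q_i$ be the remaining cells. Set $\mu_i=\mathbf E[\langle v_i,X\rangle\mid X\in Q_i]$. Adding $t(\langle v_i,X\rangle-\mu_i)$ to the $i$th piece gives a candidate for $e(s+t)$.

As $t\downarrow0$, the change in the maximum, divided by $t$, tends to $\langle v_i,X\rangle-\mu_i$ in the interior of $Q_i$. This quotient is bounded by $\delta|X|+\max_i|\mu_i|$. Dominated convergence and the Brascamp–Lieb inequality give
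$$\limsup_{t\downarrow0}\frac{e(s+t)-e(s)}t\le\Big(\sum_i\gamma(Q_i)\operatorname{Var}(\langle v_i,X\rangle\mid X\in Q_i)\Big)^{1/2}\le\delta .$$
Hence $e(1)\le\delta$. ∎

*Proof of Theorem 1.1.* We may assume that $K$ is closed. We may also assume that $\gamma(K)\ge\varepsilon$, since otherwise $P=\emptyset$ works. Take $g$ and $T$ from Lemma 2.1 with $\beta=\varepsilon$. Choose $w=c\,\varepsilon^{3/2}/\sqrt n$ so that $\gamma\{1-w<g\le1+w\}\le\varepsilon/2$, and put $\delta=w\sqrt{\varepsilon/8}$.

Let $T'$ be a maximal $\delta$-separated subset of $T$. The balls of radius $\delta/2$ around its points have disjoint interiors and lie in $T+\frac\delta2B$. By Urysohn's inequality,
$$|T'|\le\Big(1+\frac{4\,\omega(T)}{\delta\sqrt n}\Big)^n\le(1+C\varepsilon^{-7/2})^n\le(C/\varepsilon)^{4n}.$$

By dominated convergence, $g$ is within $\delta$ in $L_2$ of a maximum over finitely many $a\in T$. Round these slopes to $T'$, apply Lemma 3.1, and merge pieces with equal slopes. This gives a maximum $g'$ of at most $|T'|$ affine functions with $\|g-g'\|_2\le2\delta$.

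Let $P=\{g'\le1\}$. At every point of $K\triangle P$, either $1-w<g\le1+w$ or $|g-g'|\ge w$. Therefore $\gamma(K\triangle P)\le\varepsilon/2+4\delta^2/w^2=\varepsilon$. ∎

## 4 Analysis for the Constant Error Setting

In this section we prove Theorem 1.2. Fix an integer $q$, to be chosen in terms of $\eta$, and let $n=3mq$. Write $X=(X^1,\dots,X^q)$ with $X^j=(x^j,y^j,z^j)\in\mathbb R^{3m}$. Define
$$r_j=\frac{|X^j|^2-3m}{\sqrt{6m}},\qquad h_j=\frac{F(x^j,y^j,z^j)}{\sqrt m}.$$
Each of these variables has mean zero and variance one.

Let $A(z)$ be the $m\times m$ matrix with $x^\top A(z)y=F(x,y,z)$. It is linear in $z$, and its operator and Frobenius norms satisfy
$$\|A(z)\|_{\rm op}\le10|z|/\sqrt m,\qquad\|A(z)\|_{\rm F}\le10|z|.\tag{1}$$

The test is whether $h=(h_j)$ is asymptotically independent of the pair formed by $r=(r_j)$ and the indicator of the set.

### 4.1 Completeness: Small Polytopes Pass the Test

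**Lemma 4.1.** *Fix $j$. Let $\psi:\mathbb R^n\to\mathbb C$ be smooth, with $|\psi|\le1$ and polynomially growing derivatives. Let $M$ equal $\psi A(z^j)$ in its $(x^j,y^j)$ block and zero elsewhere, and put $W=\mathcal DM/\sqrt m$. If $P$ is an $N$-polytope with $\gamma(P)\ge\beta>0$, then for every $0<\tau\le1/2$,*
$$\big|\mathbf E[\mathbf 1_PW]\big|\le C_{\beta,q}\Big(\sqrt\tau\,\|W\|_2+\frac1\tau\sqrt{\frac{\log(N+2)}m}\Big).$$

*Proof.* Take $g$ and $T$ from Lemma 2.1. For $s\ge1$, the function $g_s=\max(g,s)$ has at most $N+1$ pieces, all with slopes in $T$. By Lemma 2.2, each of its ridges has a unit vector $e_R$ such that
$$|u_R^\top M(X)u_R|\le\frac{10}{\sqrt m}\,|\langle e_R,X\rangle|\quad\text{for all }X.$$

We now run the usual bound for the gaussian width of a finite set, with ridge measures in place of $\gamma$. For any hyperplane $H$ and unit vector $e$,
$$\int_H\exp(t\langle e,X\rangle)\,d\gamma^+=\exp(t^2/2)\,\gamma^+(H-te)\le\exp(t^2/2)/\sqrt{2\pi}.$$
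For $t\ge1$ we have $(a-t)_+\le \exp(t(a-t))$. It follows that
$$\int_R|\langle e_R,X\rangle|\,d\gamma^+\le t\,\gamma^+(R)+\exp(-t^2/2).$$

Take $t=2\sqrt{\log(N+2)}$. There are at most $(N+1)^2$ ridges, and each has $\kappa_R\le2/\beta$. By Lemma 2.3,
$$|\mathbf E[g_s\,\mathcal DM]|\le\frac{10}{\sqrt m}\Big(t\,\omega(T)+\frac2\beta\Big)\le C_\beta\sqrt{\frac{\log(N+2)}m}.\tag{2}$$

Put $w=\tau/\sqrt n$. The function $(g_{1+w}-g_1)/w$ takes values in $[0,1]$. It equals $\mathbf 1_P$ outside $\{1<g\le1+w\}$, a set of measure at most $C_\beta\tau$. Replacing $\mathbf 1_P$ by this function therefore changes $\mathbf E[\mathbf 1_PW]$ by at most $C_\beta\sqrt\tau\|W\|_2$. Now apply (2) twice, and use $w\sqrt m=\tau/\sqrt{3q}$. ∎

The next step is a characteristic-function version of Stein's method.

**Lemma 4.2.** *Let $m\to\infty$ along a sequence, and let $P_m\subseteq\mathbb R^{3mq}$ be $N_m$-polytopes with $\log(N_m+2)=o(m)$. Suppose that $(\mathbf 1_{P_m},r,h)$ converges in distribution to $(\chi,\bar r,\bar h)$. Then $\bar r$ and $\bar h$ are standard gaussian vectors in $\mathbb R^q$, and $\bar h$ is independent of $(\chi,\bar r)$.*

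*Proof.* The statement about $\bar r$ is the central limit theorem. Fix $\xi,\zeta\in\mathbb R^q$, and let
$$\psi=e^{\mathrm i\Theta},\qquad\Theta=\langle\xi,r\rangle+\langle\zeta,h\rangle .$$
Fix $j$, write $(x,y,z)=X^j$ and $A=A(z)$, and put $\xi'=2\xi_j/\sqrt6$. Then
$$\nabla_x\Theta=\frac{\xi'x+\zeta_jAy}{\sqrt m},\qquad
\nabla_y\Theta=\frac{\xi'y+\zeta_jA^\top x}{\sqrt m},\qquad
\partial_{x_a}\partial_{y_b}\Theta=\frac{\zeta_jA_{ab}}{\sqrt m}.$$
The function $W$ of Lemma 4.1 is $m^{-1/2}\sum_{a,b}A_{ab}(x_a-\partial_{x_a})(y_b-\partial_{y_b})\psi$. Expanding gives
$$W=\psi\left[h_j-\mathrm i\zeta_j\frac{|A^\top x|^2+|Ay|^2-\|A\|_{\rm F}^2}{m}-\frac{2\mathrm i\xi'h_j+(\nabla_x\Theta)^\top A\,\nabla_y\Theta}{\sqrt m}\right].$$

Let $\rho=1+|X^j|/\sqrt m$. All its moments are bounded uniformly in $m$. By (1), $(\nabla_x\Theta)^\top A\nabla_y\Theta=O(\rho^5)$, so the last fraction tends to zero in $L_2$.

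Since $\mathbf EA_{ab}^2=1/m$, each of $|A^\top x|^2/m$, $|Ay|^2/m$ and $\|A\|_{\rm F}^2/m$ has mean one. By (1), their gradients have norm $O(\rho^3/\sqrt m)$. By the Poincaré inequality, their variances are $O(1/m)$. Consequently,
$$\|W-\psi\,(h_j-\mathrm i\zeta_j)\|_2\to0 .$$
In particular, $\|W\|_2$ is bounded.

We claim that $\mathbf E[\mathbf 1_{P_m}W]\to0$. The measures $\gamma(P_m)$ converge to $\mathbf E\chi$. If this limit is zero, the claim follows from Cauchy–Schwarz. Otherwise, apply Lemma 4.1, let $m\to\infty$, and then let $\tau\to0$.

The variables $h_j$ are bounded in $L_2$, so we may pass to the limit. The function $\Phi(\xi,\zeta)=\mathbf E[\chi\, e^{\mathrm i\langle\xi,\bar r\rangle+\mathrm i\langle\zeta,\bar h\rangle}]$ then satisfies $\partial_{\zeta_j}\Phi=-\zeta_j\Phi$ for every $j$. Hence
$$\Phi(\xi,\zeta)=\Phi(\xi,0)\,e^{-|\zeta|^2/2}.$$
The same argument applied to the polytope $\mathbb R^n$ gives this identity with $1$ in place of $\chi$, and therefore also with $1-\chi$. Since $\chi\in\{0,1\}$, the lemma follows. ∎

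### 4.2 Soundness: A Convex Set That Fails the Test

Let $\bar r,\bar h$ be independent standard gaussian vectors in $\mathbb R^q$. Choose $\theta$ so that the event
$$\mathcal E=\{\bar r_j+\bar h_j/50\le\theta\text{ for all }j\}$$
has probability $1/2$. Let $p(\bar r)=\Pr[\mathcal E\mid\bar r]$.

We first check that $\bar r$ says almost nothing about $\mathcal E$ when $q$ is large. This is the familiar noise sensitivity of a maximum of many independent variables.

Let $\alpha=\Pr[\bar r_1+\bar h_1/50>\theta]$. Since $(1-\alpha)^q=1/2$, we have $q\alpha\to\log2$ and $\theta\to\infty$ as $q\to\infty$. Let $\alpha'$ be the probability that both $\bar r_1+\bar h_1/50$ and $\bar r_1+\bar h_1'/50$ exceed $\theta$, where $\bar h_1'$ is an independent copy of $\bar h_1$. The average of these two gaussian variables has strictly smaller variance than either, so $\alpha'=o(\alpha)$. Thus
$$\mathbf Ep^2=(1-2\alpha+\alpha')^q\to\tfrac14=(\mathbf Ep)^2 .$$
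We may therefore fix $q=q(\eta)$ with $\mathbf E|p-\frac12|\le\eta/2$.

*Proof of Theorem 1.2.* Define
$$K_m=\big\{X\in\mathbb R^{3mq}:\ |X^j|\le2\sqrt m\ \text{ and }\ r_j+h_j/50\le\theta\ \text{ for all }j\big\}.$$
By Lemma 2.2, on the ball $|X^j|\le2\sqrt m$ the Hessian of $r_j+h_j/50$ in $X^j$ is at least
$$\frac1{\sqrt m}\Big(\frac2{\sqrt6}-\frac{40}{50}\Big)I\succ0 .$$
Hence $K_m$ is convex.

Suppose that the theorem fails for the sets $K_m$, whichever $c_\eta$ is chosen. Then, along a sequence $m\to\infty$, there are $N_m$-polytopes $P_m$ with $\log(N_m+2)=o(m)$ and $\gamma(K_m\triangle P_m)\le1/2-\eta$. By tightness, we may pass to a subsequence to which Lemma 4.2 applies.

The constraints $|X^j|\le2\sqrt m$ hold with probability tending to one, and the boundary of $\mathcal E$ has probability zero. Since $\bar h$ is independent of $(\chi,\bar r)$,
$$\gamma(K_m\triangle P_m)\to\Pr[\chi\ne\mathbf 1_{\mathcal E}]=\mathbf E\big[\chi(1-p)+(1-\chi)p\big]\ge\frac12-\mathbf E\Big|p-\frac12\Big|\ge\frac12-\frac\eta2 .$$
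This is a contradiction. For general $n$, take $m=\lfloor n/(3q)\rfloor$ and the cylinder over $K_m$. ∎

## 5 Analysis for the Small Error Setting

In this section we prove Theorem 1.3. Let $m$ be large, let $k\ge300$, and let $X=(x,y,z)$ be a standard gaussian vector in $\mathbb R^{3m}$. We use the matrix field $M$ defined by
$$u^\top M(X)v=F(u_x\circ\cos kx,\ v_y\circ\cos ky,\ \sin kz),$$
where $u=(u_x,u_y,u_z)$ and similarly for $v$. Since $(t-\partial_t)\cos kt=k\sin kt+t\cos kt$, the resulting test function is
$$W:=\frac{\mathcal DM}{k^2\sqrt m}=\frac1{\sqrt m}F\Big(\sin kx+\frac{x\circ\cos kx}k,\ \ \sin ky+\frac{y\circ\cos ky}k,\ \ \sin kz\Big).$$
It is an odd function of $X$, so it is orthogonal to every even function.

For $\theta\in\mathbb R^{3m}$, put $S(\theta)=F(\sin\theta)/\sqrt m$. By trilinearity and part 3 of Lemma 2.2,
$$0.12\le\mathbf E\,S(kX)^2\le\tfrac18,\qquad\|W-S(kX)\|_2\le\tfrac3k\le0.01,\qquad\|W\|_2\le1.\tag{3}$$

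### 5.1 Completeness: Maxima of Few Pieces Pass the Test

The following lemma takes the place of the width bound in Lemma 4.1. Its proof adapts the entropy proof of the level-one inequality [IMR14].

**Lemma 5.1.** *Let $Q\subseteq\mathbb R^{3m}$ be convex with $\gamma(Q)\ge e^{-D}$, and let $(x,y,z)$ have law $\gamma$ conditioned on $Q$. Then*
$$\mathbf E\,\big|\mathbf E[\sin kz\mid x,y]\big|^2\le\frac{9m}k+\frac{2D}{\log k}.$$

*Proof.* Given $(x,y)$, the vector $z$ is a gaussian conditioned on a convex slice of $Q$. Each coordinate $z_l$ therefore has a log-concave conditional density $p_l$. Let $D_l=D_l(x,y)$ be the relative entropy of $p_l$ with respect to $N(0,1)$. Relative entropy with respect to a product measure is superadditive. Together with the chain rule, this gives
$$\mathbf E\sum_lD_l\le\log\frac1{\gamma(Q)}\le D.$$

We have $D_l\ge\int p_l\log p_l+\frac12\log2\pi$. The entropy bound for log-concave densities then gives $\sup p_l\le(e/\sqrt{2\pi})\,e^{D_l}$. Since $p_l$ is unimodal, its total variation as a function is $2\sup p_l$. Integrating by parts,
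$$\Big|\int p_l(t)\sin kt\,dt\Big|\le\frac{2\sup p_l}k\le\frac{3e^{D_l}}k .$$

If $D_l\le\frac12\log k$, the square of the left side is at most $9/k$. Otherwise it is at most $1\le2D_l/\log k$. Sum over $l$ and take expectations. ∎

**Lemma 5.2.** *Let $g$ be a maximum of at most $N+1$ affine functions on $\mathbb R^{3m}$. Suppose its slopes lie in a set $T\subseteq\Lambda B$ with $\omega(T)\le\Lambda$. Then*
$$|\mathbf E[gW]|\le\frac{C\Lambda}{k^2\sqrt m}\left(\sqrt{\frac{\log(N+1)}{m\log k}}+\frac1{\sqrt m}+\frac1{\sqrt k}\right).$$

*Proof.* We bound the terms of the ridge formula. Fix a ridge $R$, and put $u=u_R$ and $\Psi(X)=u^\top M(X)u$. By Lemma 2.2, $|\Psi|\le10$ and $\Psi$ is $30k$-Lipschitz.

Ridges with $\gamma^+(R)<(N+1)^{-2}/k$ contribute at most $20\Lambda/k$ in total. Let $R$ be any other ridge. Choose the sign of $u$ so that $\langle u,X\rangle=b\le0$ on $R$, and consider the convex set $Q=R+[0,k^{-2}]u$.

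For $X\in R$ we have $\varphi(X+tu)=\varphi(X)e^{-tb-t^2/2}$. Hence
$$\gamma(Q)\ge\frac{\gamma^+(R)}{2k^2}\ge(N+1)^{-2}k^{-4}.$$
The same identity shows that projecting the conditioned measure on $Q$ along $u$ gives the normalized measure $\gamma^+$ on $R$. The averages of $\Psi$ over $R$ and over $Q$ therefore differ by at most $30/k$.

Given $(x,y)$, the function $\Psi$ is linear in $\sin kz$, with a coefficient vector of norm at most $10/\sqrt m$. By Lemma 5.1,
$$\frac1{\gamma^+(R)}\Big|\int_R\Psi\,d\gamma^+\Big|\le\frac{30}k+\frac{10}{\sqrt m}\Big(\frac{9m}k+\frac{4\log(N+1)}{\log k}+8\Big)^{1/2}.$$
Sum over the ridges using $\sum_R\kappa_R\gamma^+(R)\le\Lambda$, and divide by $k^2\sqrt m$. ∎

### 5.2 Soundness: A Convex Function That Fails the Test

We need two further lemmas, which are proved in Section 6. The first supplies the hard function.

**Lemma 5.3.** *There is an absolute constant $\lambda>0$ such that, for all sufficiently large $m$ and all $k\ge300$, some convex $3$-Lipschitz function $f:\mathbb R^{3m}\to\mathbb R$ satisfies*
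$$\|f\|_4\le C,\qquad f(X)\ge3|X|-C\sqrt m\ \text{ for all }X,\qquad\mathbf E[fW]\ge\frac{\lambda}{20k^2}.$$

The second turns an approximation of an epigraph into an approximation of the function. For $L>0$, write
$$[g]_L=\max(g,-L)-\max(g,L)+L$$
for the truncation of $g$ to $[-L,L]$.

**Lemma 5.4.** *Let $f$ be as in Lemma 5.3, let $\varepsilon>0$ be smaller than a suitable absolute constant, and let*
$$K=\{(X,t)\in\mathbb R^{3m+1}:t\ge\varepsilon^{1/4}f(X)\}.$$
*Suppose that an $N$-polytope $P$ satisfies $\gamma(K\triangle P)\le\varepsilon$. Then there is a maximum $g$ of at most $N$ affine functions with the following properties.*

1. *The set $T$ consisting of $0$ and the slopes of $g$ satisfies $T\subseteq C\sqrt m\,B$ and $\omega(T)\le C\sqrt m$.*
2. *$\|f-[g]_L\|_2\le C\varepsilon^{1/16}$, where $L=\varepsilon^{-1/16}$.*

*Proof of Theorem 1.3.* Take $m=\lfloor(n-1)/3\rfloor$ and $k=\varepsilon^{-1/40}$. Suppose that an $N$-polytope approximates the convex set $K$ of Lemma 5.4 to error $\varepsilon$. If $\varepsilon_0$ is small enough, then (3) and the last two lemmas give
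$$\mathbf E\big[[g]_LW\big]\ge\frac\lambda{20k^2}-C\varepsilon^{1/16}\ge\frac\lambda{40k^2}.$$

Since $\mathbf EW=0$, one of the functions $\max(g,-L)$ and $\max(g,L)$ has inner product at least $\lambda/(80k^2)$ with $W$ in absolute value. Both satisfy the hypotheses of Lemma 5.2 with $\Lambda=C\sqrt m$. Hence
$$\sqrt{\frac{\log(N+1)}{m\log k}}+\frac1{\sqrt m}+\frac1{\sqrt k}\ge c .$$
For large $n_0$ and small $\varepsilon_0$, the last two terms add to at most $c/2$. Therefore $\log(N+1)\ge(c^2/4)\,m\log k=\Omega(n\log(1/\varepsilon))$. The bound passes from dimension $3m+1$ to dimension $n$. ∎

## 6 Proofs of Lemmas 5.3 and 5.4

### 6.1 Proof of Lemma 5.3

We would like to add a multiple of $S(kX)$ to a quadratic. The diagonal entries of the Hessian of $S$ can be too large for the sum to be convex. We remove this obstruction by a sup-convolution, in the manner of [LL86].

**Bounds on the gradient.** Write $\nabla S(\theta)=\cos\theta\circ V(\theta)$, where $V(\theta)=(\nabla F)(\sin\theta)/\sqrt m$. By Lemma 2.2,
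$$|V(\theta)|\le18,\qquad|V(\theta)-V(\theta')|\le40\,|\theta-\theta'|/\sqrt m .\tag{4}$$

Each coordinate of $V(kX)$ has the form $m^{-3/2}\sum_{j,l}\pm s_js_l'$, where the $s_j,s_l'$ are independent, symmetric and bounded by one. Such variables satisfy $\mathbf E(\sum_jc_js_j)^4\le3(\sum_jc_j^2)^2$. Applying this twice, with Cauchy–Schwarz in between, bounds the fourth moment of each coordinate by $9/m^2$. Thus
$$\mathbf E\sum_{p=1}^{3m}V_p(kX)^4\le27/m.\tag{5}$$

**Regularization.** For $0<\lambda\le1$, define
$$G(\theta)=\max_v\Big[S(\theta+v)-\frac{|v|^2}{2\lambda\sqrt m}\Big]-G_0,$$
where the constant $G_0$ is chosen so that $\mathbf E\,G(kX)=0$.

The function $G$ is $18$-Lipschitz and $2\pi$-periodic in each coordinate. It vanishes somewhere, so $|G|\le18\pi\sqrt{3m}\le100\sqrt m$. Substituting $\theta'=\theta+v$ shows that $G(\theta)+|\theta|^2/(2\lambda\sqrt m)$ is a supremum of affine functions, and hence is convex.

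Let $G$ be differentiable at $\theta$, and let $v$ be a maximizer. Then $\nabla G(\theta)=\nabla S(\theta+v)=v/(\lambda\sqrt m)$. In particular, $|v|\le18\lambda\sqrt m$. With $\Delta=\cos(\theta+v)-\cos\theta$, we have
$$\nabla G(\theta)-\nabla S(\theta)=\cos(\theta+v)\circ\big(V(\theta+v)-V(\theta)\big)+\Delta\circ V(\theta).$$
By (4), the first term has norm at most $720\lambda$. Since $\sum_p\Delta_p^4\le4|v|^2$, the second term has squared norm at most $2|v|\big(\sum_pV_p(\theta)^4\big)^{1/2}$. By (5),
$$\mathbf E\,|(\nabla G-\nabla S)(kX)|^2\le C\lambda .$$

The coordinates of $kX$ modulo $2\pi$ are independent. With respect to the uniform probability measure on the circle, each has density
$$1+2\sum_{j\ge1}e^{-j^2k^2/2}\cos j\theta\in[\tfrac12,\tfrac32].$$
The uniform measure has Poincaré constant one, so each coordinate has Poincaré constant at most three. By tensorization, so does their product. Since $G(kX)-S(kX)$ has mean zero, we can fix an absolute $\lambda>0$ such that $\|G(kX)-S(kX)\|_2\le0.01$. Together with (3), this gives
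$$\|G(kX)\|_2\le1,\qquad\mathbf E[G(kX)\,W]\ge0.1 .\tag{6}$$

**The convex function.** Put $\delta=\lambda/k^2$, and define
$$\tilde f_0(X)=\frac{|X|^2-3m}{2\sqrt m},\qquad\tilde f(X)=\tilde f_0(X)+\delta\,G(kX).$$
The function $\tilde f$ is convex by the choice of $\delta$. Let
$$f(X)=\inf_Y\big[\tilde f(Y)+3|X-Y|\big],$$
and define $f_0$ from $\tilde f_0$ in the same way. Both functions are convex and $3$-Lipschitz. Moreover, $f_0$ is even and $|f-f_0|\le100\,\delta\sqrt m$. The inequality $\tilde f_0(Y)\ge3|Y|-6\sqrt m$ gives $f(X)\ge3|X|-C\sqrt m$.

On the ball $|X|\le2\sqrt m$, the subgradients of $\tilde f$ and $\tilde f_0$ have norm at most $2+18\delta k\le3$. Hence $f=\tilde f$ and $f_0=\tilde f_0$ on this ball, whose complement has measure at most $e^{-cm}$. Since $\|\tilde f\|_2\le3$, the median of $f$ is bounded, and so $\|f\|_4\le C$.

Finally, $f-f_0-\delta G(kX)$ vanishes on the ball and is bounded by $200\,\delta\sqrt m$ in absolute value elsewhere. Using $\mathbf E[f_0W]=0$ and (6), we obtain
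$$\mathbf E[fW]\ge\delta\big(0.1-200\sqrt m\,e^{-cm/2}\big)\ge\delta/20$$
once $m$ exceeds an absolute constant. ∎

### 6.2 Proof of Lemma 5.4

Put $\sigma=\varepsilon^{1/4}$. Write the constraints of $P$ that bound $t$ from below as $t\ge\sigma\ell_i(X)$, where $\ell_i(X)=\langle a_i,X\rangle-b_i$. Let $g_0=\max_i\ell_i$, with $g_0=-\infty$ if there are no such constraints. The fibre $P_X=\{t:(X,t)\in P\}$ is either empty or an interval with left endpoint $\sigma g_0(X)$.

**The lower boundary is close to $f$.** Let $\Gamma=\{|g_0-f|\le\sigma\}$. Suppose that $X\notin\Gamma$ and $|\sigma f(X)|\le1$.

- If $g_0>f+\sigma$ at $X$, then $P_X$ misses $[\sigma f,\sigma f+\sigma^2]$.
- If $g_0<f-\sigma$ at $X$, then $P_X$ either misses $[\sigma f,\infty)$ or contains $[\sigma f-\sigma^2,\sigma f)$.

In each case, the fibres of $P$ and $K$ differ on an interval of length $\sigma^2$ inside $[-2,2]$. Therefore
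$$\gamma(\Gamma^c)\le\Pr[|\sigma f|>1]+C\varepsilon/\sigma^2\le C\sigma^2 .$$

**Removing pieces with large offsets.** Let $s=1/\sqrt{3m}$ and $X'=(1+s)X$. The density of $X'$ with respect to $\gamma$ has second moment
$$\big(1-(2s+s^2)^2\big)^{-3m/2}\le C.$$
By Cauchy–Schwarz, both $X$ and $X'$ lie in $\Gamma$ with probability at least $1-C\sigma$.

On this event, let $\ell_i$ attain the maximum at $X$. Then
$$s\langle a_i,X\rangle\le g_0(X')-g_0(X)\le3s|X|+2\sigma .$$
By the pointwise lower bound on $f$,
$$b_i=\langle a_i,X\rangle-g_0(X)\le3|X|+2\sqrt{3m}-f(X)+1\le C_1\sqrt m$$
for an absolute constant $C_1$. Let $g$ be the maximum of those $\ell_i$ with $b_i\le C_1\sqrt m$. We have shown that
$$\Pr[\,|g-f|>\sigma\,]\le C\sigma .\tag{7}$$

**Bounding the slopes.** By (7) and $\|f\|_4\le C$, there is an absolute $C_2$ with $\Pr[|g|\le C_2]\ge0.9$. Each retained piece is at least $|a_i|-b_i$ with probability greater than $0.15$. Hence $|a_i|\le b_i+C_2\le C\sqrt m$.

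Thus $g$ is $C\sqrt m$-Lipschitz and has bounded median, so $\mathbf E|g|\le C\sqrt m$. For retained pieces, $\langle a_i,X\rangle\le g(X)+C_1\sqrt m$. It follows that $\omega(T)\le C\sqrt m$.

**Truncating.** By (7) and the inequality $|f-[f]_L|\le f^2/L$,
$$\|f-[g]_L\|_2\le\frac{\|f\|_4^2}L+\sigma+CL\sqrt\sigma .$$
For $L=\sigma^{-1/4}=\varepsilon^{-1/16}$, the right side is at most $C\varepsilon^{1/16}$. ∎

## Appendix A: Proof of Lemma 2.1

Let $X_0=\mathbf E[X\mid X\in K]$. Cauchy–Schwarz, applied in the direction of $X_0$, gives $|X_0|\le\beta^{-1/2}$.

Suppose that $K\subseteq\{\langle u,X\rangle\le b\}$ with $|u|=1$. Conditioned on $K$, the variable $b-\langle u,X\rangle$ is nonnegative and has density at most $1/(\beta\sqrt{2\pi})$. Its mean is therefore at least $\beta\sqrt{2\pi}/2\ge\beta$. So this halfspace can be written as $\{\langle a,X-X_0\rangle\le1\}$ with $|a|\le1/\beta$.

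Let $T$ consist of $0$ and all vectors $a$ obtained in this way. For a polytope, use only its defining halfspaces. Then $K=\{g\le1\}$.

The function $g$ is $\beta^{-1}$-Lipschitz, so $\operatorname{Var}g\le\beta^{-2}$. Since $\Pr[g\le1]\ge\beta$, Chebyshev's inequality gives $\mathbf Eg\le1+\beta^{-3/2}$. Hence
$$\omega(T)\le\mathbf Eg+|X_0|/\beta\le3\beta^{-3/2}.$$

For $s\in[\frac12,\frac32]$, we have $g(X)\le s$ exactly when $X_0+(X-X_0)/s\in K$. The relative entropy of the law of this vector with respect to $\gamma$ is
$$\tfrac12\Big((1-s^{-1})^2|X_0|^2+n\,(s^{-2}-1+2\log s)\Big)\le C(s-1)^2\,n/\beta .$$
By Pinsker's inequality, $|\gamma\{g\le s\}-\gamma(K)|\le C|s-1|\sqrt{n/\beta}$. Taking $s=1\pm w$ proves part 2. ∎

## Appendix B: Proof of Lemma 2.2

This is the standard net argument for a random tensor. Choose the signs independently and uniformly. For fixed unit vectors $x,y,z$, Hoeffding's inequality gives
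$$\Pr\big[\,|mF(x,y,z)|>5\sqrt m\,\big]\le2e^{-25m/2}.$$
The unit sphere has a $\frac16$-net of size at most $13^m$, and $2\cdot13^{3m}e^{-25m/2}<1$. Hence some choice of signs satisfies $|F|\le5/\sqrt m$ on all triples from the net. By trilinearity, the supremum $s$ of $|F|$ over all unit triples satisfies $s\le5/\sqrt m+s/2$. This proves part 1.

For part 2, let $|(x,y,z)|\le2\sqrt m$. The second derivative of $F$ in direction $u$ is
$$2\big(F(u_x,u_y,z)+F(u_x,y,u_z)+F(x,u_y,u_z)\big).$$
Its absolute value is at most $40(|u_x||u_y|+|u_x||u_z|+|u_y||u_z|)\le40|u|^2$.

Part 3 holds because the $m^3$ monomials $x_iy_jz_l$ are orthogonal and each has second moment $v_1v_2v_3$. ∎
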